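# Conformal welding of Liouville quantum gravity surfaces with arbitrary parameters

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a $\gamma_1$-LQG surface and a $\gamma_2$-LQG surface can be conformally welded along their boundary lengths for all $\gamma_1,\gamma_2\in[0,2]$. The interface is removable, so the welding is unique. For $\gamma_1\ne\gamma_2$ this was known only when both parameters are small, or when one side is Euclidean and the other subcritical. The proof does not use SLE. We define a deterministic class of measures on the circle, any two of which weld uniquely for almost every relative rotation. We then show that Gaussian multiplicative chaos, including critical chaos, belongs to this class.

## 1. Introduction

Let $\mathbb T=\mathbb R/\mathbb Z$. For a non-atomic probability measure $\mu$ of full support on $\mathbb T$, let $G:\mathbb T\to\mathbb T$ be the inverse of $x\mapsto\mu[0,x]$. Given two such measures and $\theta\in\mathbb T$, glue the closed unit disc to the closed exterior disc by
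$$e^{2\pi iG_1(t)}\sim e^{2\pi iG_2(t+\theta)}.$$
The result is a topological sphere $\Sigma_\theta$ with a *seam* parametrized by $t\in\mathbb T$. A *welding* is a homeomorphism $\Sigma_\theta\to\hat{\mathbb C}$ that is conformal off the seam. The image $\Gamma$ of the seam is the *interface*.

We call $\Gamma$ *removable* if it has zero area and every continuous function on $\hat{\mathbb C}$ with finite Dirichlet integral off $\Gamma$ lies in $W^{1,2}(\hat{\mathbb C})$. By a cutoff and Weyl's lemma, every homeomorphism between open sets that is conformal off $\Gamma$ is then conformal. In particular the welding is unique up to Möbius maps.

For $\gamma\in(0,2]$, the LQG boundary length is the chaos $e^{\gamma h/2}dx$, where $h$ has covariance $-2\log|e^{2\pi ix}-e^{2\pi iy}|$. At $\gamma=2$ this means the critical chaos, and at $\gamma=0$ Lebesgue measure. A *$\gamma$-length* is a random probability measure whose density with respect to this measure is bounded above and below by positive random constants.

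### Previous results

- Astala, Jones, Kupiainen and Saksman [1] welded a subcritical surface to a Euclidean disc. Tecu [17] treated fields whose variance per scale increases slowly to the critical value; these do not give the critical chaos.
- Sheffield [16] treated $\gamma_1=\gamma_2<2$ by an exact coupling with SLE. Uniqueness follows from [9, 15].
- Holden and Powell [8] proved existence for $\gamma_1=\gamma_2=2$ by taking a limit of Sheffield's coupling. Kavvadias, Miller and Schoug [10] proved uniqueness, after a partial result in [12], by showing that $\mathrm{SLE}_4$ is conformally removable.
- Kupiainen, McAuley and Saksman [11], and Binder and Kojar [3], treated independent measures with $\gamma_1,\gamma_2$ sufficiently small.

Gwynne, Holden and Sun ask for an analytic proof that quantum wedges weld uniquely, and ask what happens when $\gamma_1\neq\gamma_2$ [6, Problems 6.10 and 6.11].

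### New results

**Theorem 1.** *Let $\gamma_1,\gamma_2\in[0,2]$, and let $\mu_i$ be $\gamma_i$-lengths, coupled in any way. Almost surely, for all $\theta$ outside a set of Hausdorff dimension at most $1/2$, the sphere $\Sigma_\theta$ has a welding. The interface is removable, and its parametrization by $t$ is Hölder continuous.*

**Theorem 2.** *Take independent $(\gamma_i,\alpha_i)$-quantum wedges, $i=1,2$, as defined in [8]. Here $\gamma_i\in(0,2]$, and either $\alpha_i<2/\gamma_i+\gamma_i/2$ or $\gamma_i=\alpha_i=2$. Glue the right boundary of the first to the left boundary of the second by quantum length. Almost surely there is a homeomorphism of the glued surface onto $\overline{\mathbb H}\cup\{\infty\}$ that is conformal off the seam and sends the marked points to $0,\infty$. It is unique up to scaling, and the interface is locally removable in $\mathbb H$.*

This solves the wedge part of Problem 6.10 and settles existence and uniqueness in Problem 6.11. It also gives an SLE-free proof that the critical welding of [8] exists and is unique. We do not identify the law of the interface when $\gamma_1\ne\gamma_2$. Unlike the small-parameter theorem of [11], Theorem 1 does not cover every rotation.

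Theorem 1 follows at once from two statements about the *tame* measures defined in Section 2.

**Theorem A.** *The conclusion of Theorem 1 holds for any two deterministic tame measures.*

**Theorem B.** *For each $\gamma\in[0,2]$, a $\gamma$-length is almost surely tame.*

### Method

The analytic approach of [1, 3, 11] surrounds each seam point by annuli that cross the seam twice. Such annuli degenerate where one side nearly pinches off a bubble. We allow boundedly many crossings, as [10] does for $\mathrm{SLE}_4$, so that one can go around both ends of the bubble. This fails only if an end of the bubble is matched to a bad point of the other side. A deterministic count shows that few rotations produce such matches at almost all scales.

## 2. Tame measures

Write $|P|$ for the length of an arc, $\lambda P$ for its concentric dilate (all of $\mathbb T$ if $\lambda|P|\geq1$), and $B(t,r)=[t-r,t+r]$.

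A *cell* of generation $n$ is a half-open dyadic arc of length $2^{-n}$ in the domain of $G$. A *tree* is a finite set of cells closed under taking parents. We often use the following observation. If $\mathcal C$ is a tree and $\lambda\ge1$, the cells meeting $\lambda Q+\theta$ for some $Q\in\mathcal C$ of their own generation form a tree of size at most $(\lambda+2)|\mathcal C|$.

A cell $Q$ is *$(\ell,M)$-rough* if some arc $P\subset 9Q$ with $|P|\ge2^{-\ell}|Q|$ has $|G(9Q)|>M|G(P)|$.

Let $r=2^{-n}$. A *$(K,\ell,M)$-gate* at $(t,n)$ is a pair of disjoint closed arcs of length $r/K$, called *posts*, that do not contain $t$. Their $G$-images must lie in an arc $J$ such that
$$|J|\le M|G(P)|\quad\text{for every subarc $P$ of a post with }|P|\ge 2^{-\ell}r .$$
The *far side* of the gate is the component of the complement of the posts that does not contain $t$. A *$(K,\ell,M)$-fence* is a family of at most $K$ such gates. Its *yard* is the complement of the union of their far sides.

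**Definition.** The measure $\mu$ is *tame* if there is a constant $C$ with the following two properties.

**(T1)** For all $\ell,L$ there is $M$ such that, for every tree $\mathcal C$, at most $C|\mathcal C|$ of the $(\ell,M)$-rough cells have their $L$-th ancestor in $\mathcal C$.

**(T2)** For every $\varepsilon>0$ there is $K$, and then for every $\ell$ there is $M$, such that the following holds for all large $N$. For every $t$ there is a tree $\mathcal C(t,N)$ with at most $CN$ cells such that, for all but $\varepsilon N$ values $n\le N$, some $(K,\ell,M)$-fence at $(t,n)$ has its yard covered by the generation-$n$ cells of $\mathcal C(t,N)$.

It is essential that $C$ does not depend on $L$. One may always increase $C$ and $M$, and also $K$, by shortening the posts from their far ends. Lebesgue measure is clearly tame.

## 3. A welding criterion

Fix $\theta$ and put $\Sigma=\Sigma_\theta$, $H_1=G_1$, $H_2=G_2(\cdot+\theta)$. On the two sides use coordinates $e^{2\pi i(x\pm iy)}$ with *height* $y\ge0$. The two points at infinite height are the *poles*. Let $\mathcal E$ denote the Dirichlet integral off the seam. A measure $\sigma$ on the seam is *Frostman* if, for some $C,\alpha>0$, we have $\sigma(P)\le C|H_i(P)|^\alpha$ for all arcs $P$ and $i=1,2$.

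A *$\Lambda$-bump at $(t,n)$* is a continuous $U:\Sigma\to[0,1]$ with $\mathcal E(U)\le\Lambda$ such that:

- (a) $U=1$ on $B(t,2^{-n}/\Lambda)$;
- (b) $U=0$ on a vertical ray from a point of $B(t,\Lambda2^{-n})$ to a pole;
- (c) on the seam, $U$ has bounded variation and its variation measure is Frostman.

**Proposition 3.** *Fix $\Lambda=2^\lambda$ with $\lambda\in\mathbb N$, a sequence $y_n\to0$, and a countable family of bumps. Call $n$ good for $t$ if the family contains a $\Lambda$-bump at $(t,n)$ vanishing above height $y_n$. Suppose that for some $c>0$ and all large $N$, every $t$ has at least $cN$ good $n\le N$. Then $\Sigma$ has a welding, whose interface is removable and Hölder continuous in $t$.*

*Proof.* **Step 1: approximation.** As in [1], we truncate a Beltrami coefficient. Let $\sigma_j$ be the variation measures of the bumps. By (a) and (b), their supports have dense union. The quantities
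$$[\sigma]_i=\Big(\iint\frac{\sigma(H_i^{-1}[x,x'])^2}{|x-x'|^2}\,dx\,dx'\Big)^{1/2},$$
where $[x,x']$ is the shorter arc, are subadditive in $\sigma$ and finite for Frostman $\sigma$. Choose $c_j>0$ so that $\rho=\sum c_j\sigma_j$ is a probability measure with $[\rho]_1,[\rho]_2<\infty$.

Extend $t\mapsto e^{2\pi i\rho[0,t]}$ harmonically to side 1, and by the inversion of a harmonic map to side 2. By the Radó–Kneser–Choquet theorem and the Douglas formula, we obtain a homeomorphism $\Pi:\Sigma\to\hat{\mathbb C}$. Off the seam it is an orientation-preserving diffeomorphism of finite spherical energy.

Let $\mathcal B$ be the space of continuous finite-energy functions on $\Sigma$ that are Lipschitz functions of $\Pi$ on the seam. It contains the bumps of the family. Let $\mathcal B_0$ consist of those that are Lipschitz functions of $\Pi$ near the seam. Given $U\in\mathcal B$, take a Lipschitz function $\tilde U$ of $\Pi$ that agrees with $U$ on the seam. The functions
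$$\tilde U+\operatorname{sgn}(U-\tilde U)(|U-\tilde U|-\delta)_+\in\mathcal B_0$$
converge to $U$ uniformly and in energy as $\delta\to0$.

Let $A_k=\{||z|-1|<1/k\}$. The measurable Riemann mapping theorem gives homeomorphisms $f_k:\Sigma\to\hat{\mathbb C}$, normalized at three fixed points, such that $f_k\circ\Pi^{-1}$ is quasiconformal on $\hat{\mathbb C}$ and conformal on $A_k$, and $f_k$ is conformal off $\Pi^{-1}(\overline{A_k})$. Put $g_k=f_k^{-1}$. By conformal invariance,
$$\int|\nabla(U\circ g_k)|^2\to\mathcal E(U)\qquad(U\in\mathcal B_0).\tag{1}$$
In particular the maps $\Pi\circ g_k$ have bounded energy, so they are equicontinuous by the Courant–Lebesgue lemma. Along a subsequence, $g_k$ converges uniformly to a surjection $g$.

**Step 2: existence.** Suppose $g(z)=g(z')=p$ with $z\ne z'$. Fix a closed disc $B'$ off the seam with $p\notin B'$. There are functions $U\in\mathcal B_0$ of arbitrarily small energy with $U(p)>3/4$ and $U<1/4$ on $B'$. Off the seam this is clear. If $p$ is on the seam, the gradients of the bumps at its good scales tend weakly to zero, so Mazur's lemma gives convex combinations of small energy, which we approximate in $\mathcal B_0$.

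Take a closed disc $B$ about $p$ on which $U>3/4$. For large $k$ the continuum $f_k(B)$ contains $z$ and $z'$. The diameter of $f_k(B')$ is bounded below by equicontinuity. Hence the capacity between these continua is bounded below, independently of $U$. This contradicts (1).

So $g$ is a homeomorphism, $f_k\to f=g^{-1}$ uniformly, and $f$ is a welding. Identify $\Sigma$ with $\hat{\mathbb C}$ through $f$, arrange that $\Gamma\subset\mathbb C$, and write $\eta(t)$ for the seam point $t$. By (1) and lower semicontinuity, each $U\in\mathcal B$ has $\int_{\hat{\mathbb C}}|\nabla U|^2\le\mathcal E(U)$. Thus
$$U\in W^{1,2}(\hat{\mathbb C})\quad\text{and}\quad\nabla U=0\text{ a.e. on }\Gamma .\tag{2}$$
By the Courant–Lebesgue lemma there is $b=b(\Lambda)$ such that, for each bump $U$, every annulus $s<|z-z_0|<bs$ contains a concentric circle on which $U$ oscillates by less than $1/4$. Call such a circle *quiet*.

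**Step 3: Hölder continuity.** Put $d_n=\operatorname{diam}\eta(B(t,2^{-n}))$. For good $n$, let $w_n$ be the foot of the ray in (b). No quiet circle about $w_n$ meets both this ray and the arc in (a). Since the poles are at positive distance from $\Gamma$,
$$\operatorname{dist}\big(w_n,\eta(B(t,2^{-n-\lambda}))\big)\ge c'd_{n+\lambda}.$$
Let $n_1<\dots<n_m$ be good, with gaps at least $2\lambda$. The points $w_{n_i}$ are $c'd_{n_m+\lambda}$-separated and lie within $d_{n_1-\lambda}$ of $\eta(t)$. For a large constant $m$ this forces $d_{n_m+\lambda}\le d_{n_1-\lambda}/2$. So $d_N$ decays exponentially, uniformly in $t$.

**Step 4: a covering.** This step is in the spirit of Heinonen and Koskela [7]. For a large constant $\Lambda'$, every $t$ has arbitrarily large good $n$ with
$$\text{(i) }\ d_{n-\lambda}\le\Lambda'd_{n+\lambda}\qquad\text{or}\qquad\text{(ii) }\ d_{n-\lambda}^2\le2^{-n}.$$
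Indeed, if (i) fails for all large good $n$, then $d_N=O(\Lambda'^{-cN/(2\lambda+1)})$, which gives (ii).

For such an $n$, take a quiet circle about $\eta(t)$ of radius $s\in(d_{n-\lambda},bd_{n-\lambda})$. It meets the ray, so $U<1/4$ on it. Put $U'=\min(1,(2U-\frac12)_+)$ inside the circle and $U'=0$ outside.

In case (i), also take a quiet circle of radius between $d_{n+\lambda}/(2b)$ and $d_{n+\lambda}/2$. It meets the arc in (a), so $U>3/4$ on it. Reset $U'=1$ inside it.

In both cases $U'\in\mathcal B$ and $\mathcal E(U')\le4\Lambda$. In case (i), $U'=1$ on a disc about $\eta(t)$ of area at least $c''s^2$. In case (ii), $U'=1$ on a seam arc about $t$ of $t$-length at least $c''s^2$.

By compactness, finitely many of the concentric thirds of these discs and arcs cover $\Gamma$. Apply the Vitali lemma separately to the discs and to the arcs. We obtain finitely many $U'_j$, compactly supported in discs $B_j$ with centres $z_j$ and arbitrarily small radii $s_j$, such that
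$$\Gamma\subset\bigcup_j\{U_j'=1\},\qquad\sum_j s_j^2\le C .$$

**Step 5: removability.** Let $\chi\in C_c^\infty(\mathbb C)$ be 1-Lipschitz. On $B_j$ put $\chi_j=\chi(z_j)+2s_j-4s_jU_j'$, and let
$$\chi'(z)=\min\big(\chi(z),\ \min\{\chi_j(z):z\in B_j\}\big).$$
We have $\chi_j>\chi$ near $\partial B_j$, and $\chi_j<\chi$ where $U_j'=1$. So near each point of $\Gamma$, the function $\chi'$ is a minimum of some of the $\chi_j$. Hence $\chi'\in\mathcal B$. Moreover
$$\mathcal E(\chi')\le\mathcal E(\chi)+64\Lambda\sum s_j^2,\qquad|\chi'-\chi|\le3\max s_j .$$
As $\max s_j\to0$ we get $\nabla\chi'\to\nabla\chi$ weakly in $L^2$. By (2), $\nabla\chi=0$ a.e. on $\Gamma$. Since $\chi$ is arbitrary, $\Gamma$ has zero area.

Now let $u$ be continuous with finite energy off $\Gamma$, and let $U\in\mathcal B$. The integrals of $du\wedge dU$ over the two sides are $\int_{\mathbb T}u\,dU$ and $-\int_{\mathbb T}u\,dU$. To see this on a disc, note that the area integral depends only on the boundary values of $u$. Approximate $u$ by dilates of its harmonic extension and apply Stokes' theorem.

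Thus $\int_{\hat{\mathbb C}\setminus\Gamma}du\wedge d\chi'=0$, and in the limit the same holds for $\chi$. So the $L^2$ form $du$ is closed, and equals $d\tilde u$ for some $\tilde u\in W^{1,2}$. The difference $u-\tilde u$ is constant on each side. Almost every horizontal line meets $\Gamma$ in a null set and carries a continuous version of $\tilde u$, so the two constants agree. Hence $u\in W^{1,2}$. ∎

## 4. Proof of Theorem A

Let $\mu_1,\mu_2$ be tame with a common constant $C\ge6$. In this section $C'$ denotes constants depending only on $C$.

**Lemma 4.** *Let $u:\mathbb T\to[0,1]$ be continuous and vanish off an arc $J$ with $|J|<1$. Suppose its variation measure satisfies $\sigma(I)\le A(|I|/|J|)^\alpha$ for all arcs $I$. Then $u$ has a continuous extension to $\mathbb T\times[0,\infty)$, with values in $[0,1]$ and energy at most $C(A,\alpha)$, that vanishes where $y\ge d(x):=\operatorname{dist}(x,\mathbb T\setminus J)$.*

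*Proof.* Take $U(x,y)=(1-y/d(x))_+\frac1{2y}\int_{x-y}^{x+y}u$. Where $y<d(x)$,
$$|\nabla U|\le \frac{\sigma[x-y,x+y]}{y}+\frac{2A}{d(x)}\Big(\frac{2d(x)}{|J|}\Big)^\alpha .$$
Both terms have bounded $L^2$ norm on this triangle. For the first, use $\int\sigma[x-y,x+y]^2dx\le 2yA^2(2y/|J|)^\alpha$. ∎

Call a cell $Q$ *$(K,\ell,\alpha)$-rich* if every arc in $3Q$ of length $|Q|/(3K)$ contains a cell $Q'$ of length $2^{-\ell}|Q|$ whose closure carries a probability measure $\sigma$ with
$$\sigma(H_i^{-1}I)\le4\big(|I|/|H_i(Q')|\big)^\alpha\qquad\text{for all arcs $I$ and }i=1,2.\tag{3}$$

**Lemma 5.** *For all $K$ and $\delta>0$ there are $\ell$, with $2^\ell\ge3K$, and $\alpha>0$ such that, for every $\theta$ and every tree $\mathcal C$, all but $\delta|\mathcal C|$ cells of $\mathcal C$ are rich.*

*Proof.* Let $\ell$ be large, and take $M\geq2$ from (T1) with $L=\ell$. The *offspring* of a cell are its descendants $\ell$ generations down.

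Call $Q$ *uneven* if it is rough for $G_1$, or if $Q+\theta$ meets a cell of the same generation that is rough for $G_2$. Every offspring $Q'$ of an even cell $Q$ has $|H_i(Q')|\ge|H_i(Q)|/M$. Call a cell *crowded* if it has more than $2^{\ell/2}$ uneven offspring. By (T1), the proportion of crowded cells in any tree is at most $C'2^{-\ell/2}$.

The *spoiled* cells are the smallest class that contains all crowded cells and every cell with two spoiled offspring. By minimality, the spoiled cells of a tree $\mathcal C$ lie in a finite set $\mathcal S$ with two properties: each uncrowded member has two offspring in $\mathcal S$, and each member outside $\mathcal C$ is an offspring of a member.

Counting leaves shows that at least half of $\mathcal S$ is crowded. Also $\mathcal S$ lies in a tree of size at most $|\mathcal C|+\ell|\mathcal S|$. Therefore
$$|\mathcal S|\le C'2^{-\ell/2}(|\mathcal C|+\ell|\mathcal S|),$$
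and $|\mathcal S|/|\mathcal C|$ is as small as we like for large $\ell$. Apply this to the tree of cells in $3Q$, $Q\in\mathcal C$. For all but $\delta|\mathcal C|$ cells $Q\in\mathcal C$, the three cells of $3Q$ are unspoiled.

An unspoiled cell has at most $2^{\ell/2}+1$ offspring that are uneven or spoiled. So for such $Q$ and large $\ell$, every arc in $3Q$ of length $|Q|/(3K)$ contains an even, unspoiled cell $Q'$ of length $2^{-\ell}|Q|$. Choose two non-adjacent even, unspoiled offspring of $Q'$, and iterate. Let $\sigma$ be the uniform measure on the resulting Cantor set.

Within $H_i(Q')$, the images of the $2^j$ cells chosen at step $j$ are separated by at least $M^{-j}|H_i(Q')|$. This gives (3) with $\alpha=1/\log_2M$. ∎

**Lemma 6.** *Given $K,K',\ell,M,\alpha$ with $2^\ell\geq3K$, there are $\Lambda$ and $y_n\to0$ such that the following holds for large $n$. Suppose $G_1$ has a $(K,\ell,M)$-fence at $(t,n)$ whose yard is covered by at most $K'$ rich cells $Q$ of generation $n$, each satisfying*
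$$|H_2(3Q)|\le M|H_2(P)|\quad\text{for all arcs }P\subset3Q\text{ with }|P|\ge2^{-\ell}|Q|.\tag{4}$$
*Then there is a single function, vanishing above height $y_n$, that is a $\Lambda$-bump at $(t',n)$ for all $t'\in B(t,2^{-n}/(6K))$.*

*Proof.* Put a probability measure on the middle third of each post. If the post meets the yard, use a measure given by richness. Otherwise use the measure that is uniform in the coordinate $H_1$.

For the $j$-th gate, let $u_j$ be $0$ on the far side and $1$ on the other complementary arc. Across the posts, interpolate by the distribution functions of these measures. Put $u=\min_ju_j$. Then $u=1$ on $B(t,2^{-n}/(3K))$ and $u=0$ off the yard. Its variation measure is bounded by the sum of the measures on the posts that meet the yard, so it is Frostman.

*Side 1.* Each $u_j\circ H_1^{-1}$ is constant off the arc $J_j$ of its gate. By (3) and the gate condition, Lemma 4 applies to $u_j$ or to $1-u_j$ with uniform constants. Extend each $u_j$ in this way and take the minimum.

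We have $|J_j|\to0$ uniformly as $n\to\infty$. Since the yard has length at most $K'2^{-n}$, for large $n$ some $u_j$ must vanish off $J_j$. So the extension vanishes above height $\max|J_j|$.

*Side 2.* Let $Y$ be one of the at most $K$ components of the yard. The function $u$ vanishes at its endpoints. Chaining (4) along $Y$ gives $|H_2(Y)|\le K'M^{K'}|H_2(Q')|$ for each cell $Q'$ chosen in a post that meets $Y$. So Lemma 4 applies to $u\mathbf 1_Y$ in the coordinate $H_2$.

Add these extensions, which are nonzero on disjoint triangles. The sum vanishes on the ray over an endpoint of the component containing $t$, which gives (b). ∎

The next lemma uses the independence of $C$ from $L$. Write $\mathbb T_N=2^{-N}\mathbb Z/\mathbb Z$.

**Lemma 7.** *Let $N=kL$, let "rough" refer to the parameters in (T1) for this $L$, and let $\mathcal A$ be a tree with at most $CN$ cells. For $\theta\in\mathbb T_N$, let $S(\theta)$ be the set of $j\in\{1,\dots,k\}$ such that $Q+\theta$ meets a rough cell of generation $jL$ for some $Q\in\mathcal A$ of that generation. Then*
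$$\#\{\theta\in\mathbb T_N:|S(\theta)|\ge\tau k\}\le(C'L^2)^k\,2^{(1-\tau)N}.$$

*Proof.* Fix $S=S(\theta)$, at the cost of a factor $2^k$. Let $\theta_j$ be $\theta$ truncated to $j$ digits in base $2^L$. Let $a_j$ be the number of cells of $\mathcal A$ of generation $jL$. Let $\kappa_j$ be the number of rough cells of generation $jL$ whose $L$-th ancestor meets $3Q+\theta_{j-1}$ for some $Q\in\mathcal A$ of generation $(j-1)L$.

Given $\theta_{j-1}$, there are at most $2a_j\kappa_j$ choices of $\theta_j$ if $j\in S$, and $2^L$ otherwise. The ancestors just mentioned meet $5Q+\theta$, so they all lie in one tree of size at most $7CN$. By (T1), $\sum\kappa_j\le7C^2N$. Also $\sum a_j\le CN$.

By the AM–GM inequality, the product of the numbers of choices along any admissible $\theta$ is at most
$$2^{L(k-|S|)}\,2^k(1+CL)^k(1+7C^2L)^k.$$
If the product of the out-degrees along every branch of a finite rooted tree is at most $X$, then the tree has at most $X$ leaves, because a uniformly random descent reaches each leaf with probability at least $1/X$. The lemma follows. ∎

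*Proof of Theorem A.* Fix a small $\beta>0$ and choose constants in this order:

- $L$ with $C'L^2\le2^{\beta L}$;
- $\varepsilon=\beta/(10L)$ and $K'=\lceil C/\varepsilon\rceil$;
- $K\ge2$ from (T2);
- $\ell,\alpha$ from Lemma 5, with $\delta=\varepsilon/C$;
- $M$ from (T1) and (T2), for both measures.

Let $N=kL$ be large. For $\hat t,\hat s\in\mathbb T_N$ put $\hat\theta=\hat s-\hat t$. Consider the following statements about cells of generation $jL$.

1. For some $Q\in\mathcal C_1(\hat t,N)$, the arc $Q+\hat\theta$ meets a $G_2$-rough cell.
2. For some $Q\in\mathcal C_2(\hat s,N)$, the arc $Q-\hat\theta$ meets a $G_1$-rough cell.
3. Either $\hat t$ lies in a $G_1$-rough cell, or $\hat s$ lies in a $G_2$-rough cell.

Call $(\hat t,\hat s)$ *bad* if each of the three statements holds for at least $(1-\beta)k$ indices $j\le k$.

*Counting bad pairs.* By statement 3 and symmetry, we may assume that $\hat t$ lies in a rough cell for at least $(1-\beta)k/2$ indices. Lemma 7, applied to the tree of cells containing $0$, leaves at most $2^{\beta N+(1+\beta)N/2}$ choices of $\hat t$. Given $\hat t$, statement 1 and Lemma 7 leave at most $2^{2\beta N}$ choices of $\hat\theta$. So there are at most $2\cdot2^{(1/2+4\beta)N}$ bad pairs.

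Let $E_\beta$ be the set of $\theta$ that, for infinitely many $N$, lie within $2^{-N}$ of the difference $\hat\theta$ of a bad pair. Then $\dim_H E_\beta\le\frac12+4\beta$.

*Constructing bumps.* Let $\theta\notin E_\beta$, let $N$ be large, and let $t\in\mathbb T$. Choose $\hat t,\hat\theta\in\mathbb T_N$ within $2^{-N}$ of $t,\theta$, and put $\hat s=\hat t+\hat\theta$. One of the three statements fails for more than $\beta k$ indices.

Suppose it is statement 1. At those indices, all generation-$jL$ cells of $\mathcal C_1(\hat t,N)$ satisfy (4). Discard the indices at which there is no fence, or there are more than $K'$ cells, or some cell is not rich. Each of these reasons removes at most $\varepsilon N=\beta k/10$ indices. Discard also the boundedly many indices for which $jL$ is too small or too close to $N$. At least $\beta k/2$ indices remain, and at each of them Lemma 6 gives a bump at $(t,jL)$.

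If statement 2 fails, exchange the two sides.

If statement 3 fails, use the tree of cells containing $\hat t$ and their neighbours. With $r=2^{-jL}$, use the single gate with posts $\hat t\pm[r/K,2r/K]$. The gate condition and (4) hold because neither $\hat t$ nor $\hat s$ lies in a rough cell. The same argument then applies.

Only finitely many bumps are used for each $N$. So Proposition 3 applies to every $\theta\notin E_\beta$. Let $\beta\to0$. ∎

## 5. Proof of Theorem B

### 5.1 The field

Let $a=\gamma/\sqrt2\in(0,\sqrt2]$. Fix a smooth, even, positive definite function $\mathsf k$ supported in $[-\frac18,\frac18]$, with $\mathsf k(0)=1$. Let $X_0=0$, and let the increments $X_{m+1}-X_m$ be independent smooth centred Gaussian fields on $\mathbb T$ with covariance
$$\int_{2^m}^{2^{m+1}}\mathsf k(u\operatorname{dist}(x,y))\,\frac{du}u .$$
The increment $X_{m+1}-X_m$ has range of dependence $2^{-m}/8$. Let $(\mathcal F_m)$ be the filtration of $(X_m)$. For a constant $b_0>0$, put
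$$V_m=\frac{aX_m}{\log2}-\Big(1+\frac{a^2}2\Big)m-b_0 .$$

We use the following standard facts; see [14] for $a<\sqrt2$ and [5, 13] for $a=\sqrt2$.

- If $a<\sqrt2$, then $2^{m+V_m}dx\to\mu_*$. If $a=\sqrt2$, then $2^{m+V_m}dx\to0$ and $(-V_m)2^{m+V_m}dx\to\mu_*$. The convergence is almost sure, both weakly and on each dyadic arc.
- The limit $\mu_*$ is finite and non-atomic, and has full support.
- Up to normalization, the chaos agrees with the one defined by mollification. Adding a continuous function to the field multiplies the chaos by the corresponding exponential.

For $j\neq0$, the $j$-th Fourier coefficient of the covariance of $X_\infty$ is $|j|^{-1}\int_0^{|j|}\hat{\mathsf k}$. This differs from $1/(2|j|)$ by a rapidly decreasing sequence. So $X_\infty$ can be coupled with $h/\sqrt2$ to differ from it by a smooth function. It therefore suffices to treat a probability measure $\mu$ whose density with respect to $\mu_*$ is bounded above and below.

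We also have $\mu_*=2^{V_m}\nu_m$, where $\nu_m$ is determined locally by the increments after time $m$. On an arc of length $2^{-m}/12$, after the arc is rescaled to unit length, the law of $\nu_m$ depends neither on $m$ nor on the arc.

### 5.2 Valleys

Dyadic arcs in the Euclidean coordinate are called *boxes*. For a box $I$ of generation $m$ with centre $x_I$, put
$$R_I=|I|\sup_{5I}|V_m'|,\qquad W_I=V_m(x_I)+R_I,$$
$$O_I=\sup_{5I}\big(|V_{m+1}-V_m|+|I|\,|V_{m+1}'-V_m'|\big).$$
The variable $O_I$ is independent of $\mathcal F_m$ and has Gaussian tails, uniformly in $I$. For a child $I'$ of $I$,
$$R_{I'}\le\tfrac12(R_I+O_I),\qquad W_{I'}\le W_I-\tfrac14R_I+2O_I .\tag{5}$$
Also
$$W_I-\tfrac32R_I\le V_m\le W_I\ \text{ on }I,\qquad|V_m-W_I|\le4R_I\ \text{ on }5I.\tag{6}$$

Suppose that each $Z_I$ depends only on $\mathcal F_m$ and on $(X_{m+1}-X_m)|_{5I}$, where $m$ is the generation of $I$. The boxes of one generation split into eight classes, within each of which the $Z_I$ are conditionally independent. By Hölder's inequality,
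$$\mathbb E[e^{8Z_I}\mid\mathcal F_m]\le1\ \text{ for all }I\quad\Longrightarrow\quad\exp\sum_{\operatorname{gen}I<m}Z_I\ \text{ is a supermartingale.}\tag{7}$$

A *valley of level $n\ge0$* is a connected component $v$ of $\{I:W_I\le-n\}$ in the binary tree of boxes.

- Its *top* is its largest box.
- Its *exits* are the children of its boxes that are not in $v$.
- Its *floor* $\operatorname{fl}v$ is the top with the exits removed.

Each valley of level $n+1$ lies in a unique valley of level $n$, its *parent*, and its floor lies in the floor of the parent. We consider only the level-0 valley $v_0$ containing $\mathbb T$, and its descendants. A *grove* is a nonempty finite set of such valleys that is closed under taking parents.

Order the children of each valley by the generation of their tops, and then from left to right. This gives each valley a label, which is a finite sequence of positive integers. Whether a box of generation $m$ belongs to the valley with a given label is determined by $\mathcal F_m$. A *label set* is a deterministic finite set of labels closed under prefixes. Labels that never occur contribute zero to all sums below.

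### 5.3 Two supersolutions

Let $\Delta$ have the law of $V_{m+1}(x)-V_m(x)$, so that $2\,\mathbb E2^{s\Delta}=2^{(s-1)(sa^2/2-1)}$. Put $e_s(x)=\min(2^{sx},1)$. In the critical case, the next lemma perturbs the functions behind the truncated derivative martingale [2, 5].

**Lemma 8.** *There are $1<q<p<2$ and functions $\phi,\psi$ such that, for $(f,s)=(\phi,p)$ and $(f,s)=(\psi,q)$,*
$$0\le f\le Ce_{s/2},\qquad2\,\mathbb Ef(x+\Delta)\le f(x)-c2^{sx}\quad(x\le0).$$
*For each $L$, $\phi(x+L)=o(\psi(x))$ as $x\to-\infty$. For $x\le0$, we have $\psi(x)\ge2^x$ if $a<\sqrt2$, and $\psi(x)\ge|x|2^x$ if $a=\sqrt2$.*

*Proof.* If $a<\sqrt2$, take $p<2/a^2$, $\phi=e_p$ and $\psi=e_1+e_q$.

Let $a=\sqrt2$ and $s\in(1,2)$. On $x\le0$, the function $e_1(x)-2\mathbb Ee_1(x+\Delta)$ is continuous and positive. As $x\to-\infty$, the ratio $2\mathbb Ee_s(x+\Delta)/e_s(x)$ tends to $2^{(s-1)^2}>1$. So $\phi_s=e_1-\varepsilon e_s$ satisfies the displayed inequalities for small $\varepsilon$. Take $\phi=\phi_p$.

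Tilting by $2\cdot2^\Delta$ turns $\Delta$ into a centred Gaussian $\mathcal N$. Hence $g(x)=\max(-x,0)2^x$ satisfies, for $x\le0$,
$$2\,\mathbb Eg(x+\Delta)=g(x)+2^x\,\mathbb E(x+\mathcal N)_+\le g(x)+C2^{qx}.$$
Take $\psi=g+A\phi_q$ with $A$ large. ∎

For a box $I$ of generation $m$, define
$$\Phi_n(I)=\frac1{|I|}\int_I\phi(V_m+n)+\varepsilon_0e_p(W_I+n).$$
Define $\Psi_n(I)$ in the same way from $\psi$ and $q$. Suppose $W_I\le-n$. By (5), (6) and Lemma 8, summing over the two children $I'$ of $I$,
$$\mathbb E\Big[\sum_{I'}\Phi_n(I')\Bigm|\mathcal F_m\Big]-\Phi_n(I)\le-2^{p(W_I+n)}\big(c2^{-3pR_I/2}+\varepsilon_0-C\varepsilon_02^{-pR_I/4}\big).$$
Fix $\varepsilon_0$ small. Treating large and bounded $R_I$ separately, we get
$$\mathbb E\Big[\sum_{I'}\Phi_n(I')\Bigm|\mathcal F_m\Big]\le\Phi_n(I)-\tfrac{\varepsilon_0}2\,2^{p(W_I+n)}.\tag{8}$$
The same holds for $\Psi_n$, with $q$ in place of $p$.

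Every exit of $v_0$ has $\Psi_0\ge\varepsilon_0$. So the expected number of such exits is at most $\Psi_0(\mathbb T)/\varepsilon_0$, which tends to $0$ as $b_0\to\infty$. Changing $b_0$ only multiplies $\mu_*$ by a constant. It is therefore enough to prove tameness almost surely on the event
$$\Omega_0=\{v_0\text{ has no exit}\}.$$

### 5.4 Bounds valid on all groves

For a valley $v$ of level $n$, put
$$S(v)=\sum_{I\in v}2^{q(W_I+n)},\qquad A(v)=1+S(v)+\#\{\text{exits of }v\}+2^n\mu_*(\operatorname{fl}v).$$
Let $n(I)=\lfloor-W_I\rfloor$. The top of a child valley of $v$ is either the top of $v$, or a child of a box $I\in v$ with $n(I)=n$. So $v$ has at most $8A(v)$ children.

Let $0\le L<D\le\infty$. A box $I\in v$ is *armed* if some $I_0\in v$ containing $I$ has $W_{I_0}\le-n-D$, and all boxes from $I_0$ down to $I$ have $W\le-n-L$. A *deep return* of $v$ is a child $I'$ of an armed box with $W_{I'}>-n-L$. Let $N_{L,D}(v)$ be the number of deep returns.

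**Lemma 9.** *There are $c,C>0$, and for each $L$ there is $D<\infty$, such that every label set $\mathcal A$ satisfies*
$$\mathbb E\exp\Big(c\sum_{v\in\mathcal A}A(v)\Big)\le e^{C|\mathcal A|},\qquad\mathbb E\exp\Big(c\sum_{v\in\mathcal A}N_{L,D}(v)\Big)\le e^{C|\mathcal A|}.$$

*Proof.* Fix $\delta>0$ such that $\delta\Psi_n\le\varepsilon_0/2$ always. By Lemma 8 and $p>q$, for large $D$ we have $\Phi_{n+L}(I)\le\delta\Psi_n(I)$ whenever $W_I\le-n-D$. We also allow $D=\infty$, in which case no box is armed.

Let $v$ have level $n$. Put $\Theta_v=\Phi_{n+L}$ on its armed boxes, and $\Theta_v=\delta\Psi_n$ on its other boxes and on its exits. For armed $I\in v$, define
$$h_v(I)=2^{p(W_I+n+L)},\qquad d_v(I)=\sum_{I'}\Phi_{n+L}(I')-\Phi_{n+L}(I)+\tfrac{\varepsilon_0}4h_v(I).$$
For unarmed $I\in v$, define
$$h_v(I)=2^{q(W_I+n)},\qquad d_v(I)=\delta\Big(\sum_{I'}\Psi_n(I')-\Psi_n(I)+\tfrac{\varepsilon_0}4h_v(I)\Big).$$
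An armed child of an unarmed box has $W\le-n-D$. A deep return has $\Phi_{n+L}\ge\varepsilon_0\ge\varepsilon_0/2+\Theta_v$. Therefore
$$d_v(I)\ge\sum_{I'}\Theta_v(I')-\Theta_v(I)+c\,h_v(I)+\tfrac{\varepsilon_0}2\#\{\text{deep returns among the }I'\}.\tag{9}$$

By (8), (5) and Lemma 8,
$$\mathbb E[d_v(I)\mid\mathcal F_m]\le-c\,h_v(I),\qquad|d_v(I)|\le C\min\big(1,h_v(I)^{1/2}4^{O_I}\big).$$
Let $d(I)$ and $h(I)$ be the sums of $d_v(I)$ and $h_v(I)$ over the valleys $v\in\mathcal A$ that contain $I$. These valleys have distinct levels, so the numbers $h_v(I)\le1$ are distinct terms of two geometric progressions. Hence
$$|d(I)|\le C(1+O_I),\qquad d(I)^2\le C\,h(I)\,16^{O_I}.$$
Since $e^x\le1+x+x^2e^{|x|}$, for small $\lambda>0$ we obtain
$$\mathbb E[e^{\lambda d(I)}\mid\mathcal F_m]\le1-c\lambda h(I)+C\lambda^2h(I)\le1 .$$
None of these constants depends on $L$ or $D$.

Now apply (7), sum (9) over the boxes of generation less than $m$, and use Fatou's lemma. The $\Theta_v$ terms telescope. What remains of them is at least $-C$ from the top, at least $\delta\varepsilon_0$ from each exit, and the sum of $\Theta_v$ over the generation-$m$ boxes of $v$. This proves the second bound.

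With $D=\infty$, it gives the same exponential bound for the quantities
$$S(v)+\#\{\text{exits of }v\}+\liminf_m2^m\int_{\operatorname{fl}v}\psi(V_m+n).$$
In particular $\operatorname{fl}v$ is a finite union of boxes. Also $S(v)<\infty$, so $V_m\to-\infty$ uniformly on $\operatorname{fl}v$. By the last assertion of Lemma 8, the liminf is then at least $2^{n-1}\mu_*(\operatorname{fl}v)$. ∎

We pass from label sets to all groves by a union bound. A label set of size $s$ is determined by its shape as a plane tree and by the gaps between successive sibling indices. For a grove with $\sum A(v)\le x$, the gaps sum to at most $8x$. So its labels lie in a deterministic family of at most
$$4^s\binom{8x+s}{s}\le C^se^{cx/2}$$
label sets, with $c$ as in Lemma 9. Hence the probability that some grove of size $s$ has $\sum A(v)\in(x-1,x]$ is at most $C^se^{-cx/2}$.

Sum over integers $x\geq C_0s$, for a large constant $C_0$, and apply Borel–Cantelli. Almost surely,
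$$\sum_{v\in\mathcal A}A(v)\le C_0|\mathcal A|\qquad\text{for all large groves }\mathcal A.\tag{10}$$
There are finitely many groves of each size, so "all large" means all but finitely many.

By (10), large groves of size $s$ have their labels in a deterministic family of at most $C_1^s$ label sets. This gives the following.

**Union principle.** *If an event depending on a label set has probability at most $(2C_1)^{-s}$ for each label set of size $s$, then almost surely it fails for all large groves.*

In particular, for each $L$ and the corresponding $D$, almost surely
$$\sum_{v\in\mathcal A}N_{L,D}(v)\le C|\mathcal A|\quad\text{for all large groves, with $C$ independent of $L$}.\tag{11}$$
On $\Omega_0$, the finiteness of $S(v_0)$ shows that $W_I\to-\infty$ uniformly as $|I|\to0$. So at each level there are finitely many valleys, and their floors partition $\mathbb T$.

### 5.5 Regular boxes

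A box $I$ is a *key box* of $\mathcal A$ if the valley of level $n(I)$ containing it belongs to $\mathcal A$. By (10), a large grove has at most $4C_0|\mathcal A|$ key boxes. Put
$$\xi_I=\max(R_I,O_I,O_{\mathrm{parent}(I)}),$$
omitting the last term for $I=\mathbb T$.

Fix $b\ge1$ and an increasing function $\omega$ with $\omega(0+)=0$. A box of generation $m+2$ is *alive* if its middle third $\pi$ satisfies
$$\nu_m(\pi)\ge1/b,\qquad\nu_m(J)\le\omega(|J|/|\pi|)\ \text{ for all arcs }J\subset\pi .$$
In that case we call $\pi$ a *probe*. Otherwise the box is *dead*. Since $\nu_m$ is non-atomic with full support, we can choose $b,\omega$ to make the probability of being dead as small as we like.

A box $I$ of generation $m$ is *regular* if $\xi_I\le b$ and each generation-$(m+1)$ box in $5I$ has a half that is alive.

**Lemma 10.** *For every $\varepsilon>0$ there are $b,\omega$ such that, almost surely on $\Omega_0$, every large grove satisfies*
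$$\sum_{I\text{ key and irregular}}(1+\xi_I)\le\varepsilon|\mathcal A|.$$

*Proof.* We first show that $\sum_{I\text{ key}}\xi_I^{3/2}\le C|\mathcal A|$.

Let $n_{\mathcal A}(I)$ be the largest level of a valley of $\mathcal A$ containing $I$. Put $w_I=2^{-q(n(I)-n_{\mathcal A}(I))}$, with $w_I=0$ for $I\notin v_0$. Key boxes have $w_I=1$, and $\sum_Iw_I\le4\sum_vS(v)$.

A box $I$ and its child $I'$ lie in the same valleys at all levels up to $n_0=\min(n(I),n(I'))$. So either $n_{\mathcal A}(I')=n_{\mathcal A}(I)$, or $n_{\mathcal A}(I)\ge n_0$. In both cases $w_{I'}\le w_I2^{q(n(I)-n(I'))_+}$. By (5), this gives
$$w_{I'}\le\tilde w_I:=\min(1,4\cdot16^{O_I}w_I).$$
If $O_I\le R_I/8$, then $w_{I'}\le w_I$ and $R_{I'}\le\frac9{16}R_I$. Otherwise $R_{I'}\le5O_I$. Thus
$$\sum_{I'}w_{I'}R_{I'}^{3/2}\le\tfrac{27}{32}w_IR_I^{3/2}+C\tilde w_IO_I^{3/2}.$$
Sum over generations and use $R_{\mathbb T}=0$. We get $\sum_I w_IR_I^{3/2}\le CZ$, where $Z=\sum_I\tilde w_IO_I^{3/2}$. A key box and its parent both have $\tilde w=1$, so $\sum_{I\text{ key}}\xi_I^{3/2}\le CZ$.

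By convexity and the Gaussian tails of $O_I$,
$$\mathbb E\big[e^{8\tilde w_IO_I^{3/2}}\bigm|\mathcal F_m\big]\le1+4w_I\,\mathbb E\big[16^{O_I}e^{8O_I^{3/2}}\big]\le e^{Cw_I}.$$
So (7) gives $\mathbb E\exp(Z-C\sum_Iw_I)\le1$ for each label set. The union principle and (10) now give $Z\le C|\mathcal A|$ for large groves, as claimed.

By Hölder's inequality, it remains to bound the number of irregular key boxes by $2\varepsilon's$, where $s=|\mathcal A|$ and $\varepsilon'$ is arbitrarily small. For large $b$, at most $\varepsilon's$ key boxes have $\xi_I>b$.

Suppose another $\varepsilon's$ are irregular. Then at least $j=\lceil\varepsilon's/5\rceil$ distinct boxes have both halves dead. Among the halves of $j$ distinct boxes there are $j$ pairwise disjoint ones, as one sees by counting the minimal ones.

Fix a label set, and list its key boxes by generation and then from left to right. Each of the first $4C_0s$ key boxes $I$, of generation $m$ say, gives at most 20 *candidates*: the generation-$(m+2)$ boxes in $5I$. They are known at time $m$. Fix $j$ positions in the list of candidates, and let $\mathcal K_m$ be the candidates in those positions that are known by time $m$. Let $\delta$ bound the probability that a given box is dead.

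The middle thirds of disjoint boxes of generation at most $m+2$ are at least $2^{-m}/6$ apart. So the events that these boxes are dead are independent given $\mathcal F_m$. A newly known candidate has conditional probability at most $\delta$ of being dead. Hence
$$\delta^{\,j-|\mathcal K_m|}\,\mathbf 1\{\mathcal K_m\text{ pairwise disjoint}\}\prod_{K\in\mathcal K_m}\mathbb P(K\text{ dead}\mid\mathcal F_m)$$
is a supermartingale with mean at most $\delta^j$.

The probability that some $j$ candidates are disjoint and dead is therefore at most $2^{80C_0s}\delta^{\varepsilon's/5}$. For small $\delta$ the union principle applies. ∎

From now on we work deterministically on $\Omega_0$. Constants may depend on the sample and on the density of $\mu$.

Say that a box $I$ *serves level $n$* if $0<W_I+n\le5\xi_I$. A box serves at most $5(1+\xi_I)$ levels.

Let $v\in\mathcal A$ have level $n$. By (5) and (6), its exits and the parent of its top all serve level $n$. They are key boxes, because their own valleys are ancestors of $v$.

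If a regular box $I$ of generation $m$ serves level $n$, then $|V_m+n|\le9b$ on $5I$. So its probes satisfy
$$\mu(\pi)\ge c_b2^{-n},\qquad\mu(J)\le C_b2^{-n}\omega(|J|/|\pi|)\quad\text{for arcs }J\subset\pi.\tag{12}$$

### 5.6 Proof of (T2)

Let $x=G(t)$. Let $\mathcal T_m$ consist of the generation-$m$ box containing $x$ and its two neighbours. Let $m_n$ be the least $m$ such that all boxes of $\bigcup_{m'\ge m}\mathcal T_{m'}$ have $W\le-n$. Then $m_n\to\infty$, uniformly in $x$.

The parents of the boxes in $\mathcal T_{m+1}$ lie in $\mathcal T_m$. So the boxes of $\bigcup_{m\ge m_n}\mathcal T_m$ lie in at most three valleys of level $n$. These valleys, for $n\le N$, form a grove $\mathcal A$ with $N+1\le|\mathcal A|\le3(N+1)$.

Let $\mathcal C(t,N)$ consist of the cells $Q$, of generation $n\le N$, such that $G(Q)$ meets the floor of a level-$n$ valley of $\mathcal A$. This is a tree. Each floor consists of at most $A(v)$ arcs, of total mass at most $C2^{-n}A(v)$. So $|\mathcal C(t,N)|\le CN$ by (10).

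For large $n$, let $P_n$ be a box of $\mathcal T_{m_n-1}$ with the largest $W$. Then $W_{P_n}>-n$ and $m_{n(P_n)}\le m_n-1$, so $P_n$ is a key box. It serves level $n$, because
$$-n\ge V_{m_n}(x)\ge W_{P_n}-5\xi_{P_n}.$$

By Lemma 10 and (10), we can choose $b,\omega,K$ so that two things hold for all but $\varepsilon N$ levels $n\le N$. First, all key boxes serving $n$ are regular. Second, the level-$n$ valleys of $\mathcal A$ have fewer than $K$ exits in total. We also take $K>1/c_b$, so that by (12) each of the relevant probes contains the $G$-image of a post.

For such an $n$, build the following gates.

- One gate has its posts in probes of $P_n$ inside the left and right boxes of $\mathcal T_{m_n}$. These boxes lie in $5P_n$.
- For each exit $E$ of these valleys that is strictly contained in a box of $\mathcal T_{m_n}$, one gate has its posts in probes of $E$ inside the two neighbours of $E$. Since $W_E>-n$, we have $x\notin3E$. So $G^{-1}(E)$ is on the far side.

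For each $\ell$, the second inequality in (12) gives the gate condition with a uniform $M$, taking $J=5P_n$ or $J=5E$. The $G$-image of the yard lies in the boxes of $\mathcal T_{m_n}$ and avoids these exits. It therefore lies in the floors. This proves (T2). ∎

### 5.7 Proof of (T1)

We use the following remark twice.

$(\ast)$ *Among the valleys of a given level whose floors meet an arc $J$, at most seven have a top of length at least $|J|/3$.*

Indeed, each such valley contains one of the at most seven boxes that meet $J$ and have length in $(|J|/6,|J|/3]$.

For a tree $\mathcal C$, let $\mathcal A(\mathcal C)$ be the grove of valleys whose floor meets $G(Q)$ for some $Q\in\mathcal C$ whose generation equals the level of the valley.

**Lemma 11.** $|\mathcal A(\mathcal C)|\le C|\mathcal C|$.

*Proof.* We may assume that $\mathcal A=\mathcal A(\mathcal C)$ is large. Only boundedly many valleys have top $\mathbb T$. So by Lemma 10 with $\varepsilon=1/40$, at least half of the valleys of $\mathcal A$ have a top with a regular parent. It suffices to bound the number of such valleys of level $n$ whose floors meet $J=G(Q)$, where $\mu(J)=2^{-n}$.

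By $(\ast)$, all but seven have a top shorter than $|J|/3$. One neighbour of such a top lies in $J$ and contains a probe satisfying (12). Each probe arises from at most two of these valleys.

Fix an integer $k>2/c_b$, and then $\rho>0$ with $kC_b\omega(\rho)<c_b/2$. A probe meets only boundedly many probes whose length ratio to it lies in $[\rho,1/\rho]$. So if there were sufficiently many probes, we could select $k$ of them such that any two are disjoint or have length ratio outside $[\rho,1/\rho]$. By (12), their union would have mass at least $kc_b2^{-n-1}>\mu(J)$. This is impossible. ∎

Call a cell $Q'$ *$M$-unbalanced* if an adjacent cell $Q''$ of the same generation has $|G(Q'')|>M|G(Q')|$. If $9Q$ contains no $M$-unbalanced cell of length $2^{-\ell-1}|Q|$, then chaining shows that $Q$ is not $(\ell,M')$-rough, for some $M'=M'(\ell,M)$. Each unbalanced cell lies in $9Q$ for at most nine cells $Q$ of that generation. So, after enlarging the tree as in Section 2, (T1) follows from the next claim.

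**Claim.** *There is $C$ such that for each $L$ there is $M$ with the following property. For every tree $\mathcal C$, at most $C|\mathcal C|$ of the $M$-unbalanced cells have their $L$-th ancestor in $\mathcal C$.*

*Proof.* Let $\mathcal A=\mathcal A(\mathcal C)$. Trees with $|\mathcal A|$ bounded have bounded depth, and are handled by increasing $M$. So assume that $\mathcal A$ is large.

Let $L'>L$. Call a valley $w$ of level $n+L'$ *heavy* if its level-$n$ ancestor is in $\mathcal A$ and $\mu(\operatorname{fl}w)>2^{-n-L}/8$. Suppose there are $k$ heavy valleys. Apply (10) to the grove obtained from $\mathcal A$ by adding them and their ancestors:
$$c\,k\,2^{L'-L}\le\sum_{w\text{ heavy}}A(w)\le C_0(|\mathcal A|+L'k).$$
Fix $L'$ so large that this forces $L'k\le|\mathcal A|$. Then $\sum_{w\text{ heavy}}A(w)\le2C_0|\mathcal A|$. Let $D$ correspond to $L'$ in Lemma 9.

Let $Q'$ be an unbalanced cell of generation $n+L$ whose $L$-th ancestor is in $\mathcal C$. Put $J'=G(Q')$ and $J''=G(Q'')$. Choose a valley $v\in\mathcal A$ of level $n$ whose floor meets $J'$.

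We discard $Q'$ in two situations. The first is that $G(3Q')\not\subset\operatorname{fl}v$; this discards at most $CA(v)$ cells for each $v$. The second is that $J'$ meets the floor of a heavy valley $w$ of level $n+L'$; this discards at most $CA(w)$ cells for each $w$. In total at most $C|\mathcal A|$ cells are discarded.

For each remaining $Q'$, at least eight floors of level $n+L'$ meet $J'$. By $(\ast)$, one of these valleys has a top shorter than $|J'|/3$. The parent $P$ of this top meets $J'$ and satisfies
$$|P|<|J'|,\qquad W_P>-n-L'.$$
Consider the chain of boxes $I\supseteq P$ with $|I|<|J''|$. It has at least $\log_2M$ members. All of them belong to $v$, since they meet its floor and are shorter than its top.

A given box lies in the chains of at most four cells of any one generation. Indeed, it meets $J'$ but does not contain $J''$. So $Q'$ is among the first two or the last two cells whose images meet the box.

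There are now two cases.

*Case 1: some box of the chain has $W\le-n-D$.* Since $W_P>-n-L'$, the chain contains a deep return of $v$. By (11), at most $C|\mathcal A|$ cells are of this kind.

*Case 2: every box $I$ of the chain has $n\le n(I)<n+D$.* These are key boxes of the grove obtained from $\mathcal A$ by adding $D$ generations of descendants. Iterating (10), that grove has at most $C(D)|\mathcal A|$ key boxes. Each is used for at most $D$ values of $n$. So at most $4D\,C(D)|\mathcal A|/\log_2M$ cells are of this kind, and this is at most $|\mathcal A|$ for large $M$.

The total is at most $C|\mathcal A|$, with $C$ independent of $L$. Lemma 11 completes the proof. ∎

This proves Theorem B, and hence Theorem 1.

## 6. Proof of Theorem 2

We use three standard properties of a quantum wedge $(\mathbb H,h,0,\infty)$ [4, 8].

- The field is the sum of a radial function, continuous away from $0$, and the independent lateral part of a Neumann free field.
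- Bounded boundary intervals have finite quantum length, and each boundary ray has infinite length.
- The law of the surface is unchanged by adding a constant to the field.

Let $\mathfrak l_1,\mathfrak l_2$ be the two boundary measures.

**Charts along the seam.** Fix compact intervals $J_1\subset(0,\infty)$ and $J_2\subset(-\infty,0)$ with rational endpoints. Near $J_i$, the field differs from a Neumann free field by a continuous function. After a Möbius map, $\mathfrak l_i|_{J_i}$ is therefore the restriction to an arc of the circle chaos times a positive continuous density. Extend the two densities to the circle so that the total masses agree.

By Theorem 1, for almost every offset, the gluing of $\mathfrak l_1|_{J_1}$ to $\mathfrak l_2|_{J_2}$ has a chart at each interior point of the overlap. By a chart we mean a local homeomorphism into $\mathbb C$, conformal off the seam, under which the seam is locally removable. The exceptional set in Section 4 is specified by countably many finite choices, so it can be taken jointly measurable.

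The actual offset is $\mathfrak l_1[0,\min J_1]-\mathfrak l_2[\max J_2,0]$. We show that it has a conditional density. Choose a smooth function $\chi$, compactly supported in $\{0<|z|<\min J_1\}$, with mean zero on every semicircle about $0$. Take it nonnegative and not identically zero on $\mathbb R_+$.

We can write $h_1=h'+\zeta\chi$, where $\zeta$ is a Gaussian independent of $h'$. Given $h'$ and $h_2$, the two restricted measures are fixed, and the offset is a smooth function of $\zeta$ with positive derivative. So the offset almost surely avoids the exceptional set.

Taking all $J_1,J_2$, we find that every seam point other than $0,\infty$ has a chart. By removability these charts are conformally compatible, and every solution of the welding problem is conformal in them. This gives uniqueness and local removability.

**The two ends.** The glued surface without its marked points is now a bordered Riemann surface whose double is an annulus. It is therefore conformally equivalent to
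$$\{x_-<\operatorname{Re}z<x_+,\ 0\le\operatorname{Im}z\le\pi\},\qquad-\infty\le x_-<x_+\le\infty,$$
where $x_-$ corresponds to the marked point $0$. The coordinate $z$ is unique up to real translation.

Suppose $x_->-\infty$. Let $\tau\in(0,\infty)$ be the quantum length at which the seam first reaches
$$\operatorname{Re}z=x_-+\min\big(1,(x_+-x_-)/2\big).$$
By uniqueness of the conformal structure, $\tau$ is a function of the two surfaces. It is universally measurable, since its graph is analytic.

Doubling both length measures preserves the law of the pair and the event $\{x_->-\infty\}$, but doubles $\tau$. No nonzero finite measure on $(0,\infty)$ is invariant under doubling. So $x_-=-\infty$ almost surely, and in the same way $x_+=\infty$. The map $e^z$ is the required welding. ∎

For two $(2,2)$-wedges, [8] identifies one solution as $\mathrm{SLE}_4$. Theorem 2 therefore also gives a new proof of the removability theorem of [10].
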